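\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\T}{{\mathsf T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}

\title{A Skolem--Mahler--Lech theorem in several variables\\ and cancellation in the powers of a polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the zeros of any sequence on $\Z^d$ that satisfies a linear recurrence with polynomial coefficients in each variable. Up to an exceptional set, which is bounded with a power saving, they fill finitely many residue classes inside rational polyhedral cones. The result covers the coefficients of all rational, algebraic and D-finite power series in several variables. For the powers of an aperiodic complex Laurent polynomial $f$, we show that almost no cancellation occurs: the number of terms of $f^n$ is asymptotic to $n^d$ times the volume of the Newton polytope, and almost every coefficient has the exponential size of a saddle point contribution.
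\end{abstract}

\section{Introduction}

The Skolem--Mahler--Lech theorem \cite{Lech} describes the set
$$
Z(u):=\{ s \, | \, u(s)=0 \}
$$
when $u:\N\to\C$ satisfies a linear recurrence with constant coefficients. This set is a finite union of arithmetic progressions and a finite set. Rubel \cite{Rubel} asked what happens when the coefficients of the recurrence are polynomials in $s$. B\'ezivin \cite{Bezivin} and Methfessel \cite{Methfessel} proved that the conclusion persists if the finite set is replaced by a set of density zero. Finiteness is known under additional hypotheses \cite{BBY}.

We consider the same problem for sequences of several integer variables, the basic example being the Taylor coefficients of a rational function. In positive characteristic, Adamczewski and Bell \cite{AB} solved it for all algebraic series. They also point out that their theorem has no counterpart in characteristic zero. Indeed, any polynomial on $\N^d$ has a rational generating function, so deciding whether $Z(u)$ is empty contains Hilbert's tenth problem. What one can hope for is a description of $Z(u)$ up to a sparse set, as in the theorem of B\'ezivin and Methfessel. Structure theorems are available for exponential polynomials \cite{Laurent} and for D-finite series whose coefficients take finitely many values \cite{BC}, but neither class contains even the binomial coefficients. The dynamical proof of the one variable theorem \cite{BGT} does not carry over directly, because in several variables a coefficient sequence need not come from an orbit of commuting rational maps \cite[Example 5.4]{BHS}. To our knowledge, the problem was open already for rational functions of two variables.

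A case of independent interest is the sequence of coefficients of $f^n$, where $f$ is a Laurent polynomial in $d$ variables. These are the convolution powers of a finitely supported sequence on $\Z^d$. If the coefficients of $f$ are positive, the support of $f^n$ is an iterated sumset. Khovanskii \cite{Kho} proved that its cardinality is eventually a polynomial in $n$, whose leading term is given by the volume of the Newton polytope. With complex coefficients, terms may cancel. Counting the terms of a power is then an old problem, see \cite{SZ} for a fixed exponent and \cite{AS} for finite fields. Duistermaat and van der Kallen \cite{DvdK} proved that every rational direction in the Newton polytope carries infinitely many nonzero coefficients, which says nothing about a given power. The local limit theorems for complex sequences \cite{DSC,RSC} give lower bounds only near finitely many directions.

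In this article, we prove a structure theorem for $Z(u)$ in any number of variables, with a power saving bound for the exceptional set. We then show that the asymptotic form of Khovanskii's theorem holds for arbitrary complex coefficients, while its exact form fails.

\paragraph{Notation.} We write $|s|$ for the sup norm, $(e_i)$ for the canonical basis of $\Z^d$, $\triangle$ for the symmetric difference, and $\B_N:=\{s\in\Z^d \, | \, |s|\le N\}$. We often use the elementary bound
\begin{equation}
\label{zeros}
\#\{ s\in\B_N \, | \, \Delta(s)=0\}\le (\deg\Delta)\,(2N+1)^{d-1}
\end{equation}
for a nonzero polynomial $\Delta$. A \emph{path} is a sequence of lattice points with steps $\pm e_i$. Any two lattice points $s,s'$ are joined by a path of length at most $d\,|s-s'|$ that stays within distance $1$ of the segment $[s,s']$. The \emph{chambers} of a finite family of rational hyperplanes through the origin are the connected components of its complement in $\R^d$. We let $[x^\ell]\,g$ denote the coefficient of $x^\ell$ in $g$, and $\T(g)$ the number of nonzero coefficients of $g$. Finally, $\theta_i:=x_i\,\partial/\partial x_i$. The letter $C$ denotes constants that depend only on the sequence or the polynomials under consideration.

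\section{Assumptions and main results}

Our first result concerns the following class of sequences.

\begin{assumption}
\label{ass1}
The sequence $u:\Z^d\to\C$ satisfies, for each $i\in\{1,\dots,d\}$, a recurrence
$$
\forall\, s\in\Z^d,\qquad \sum_{k=0}^m p_{i,k}(s)\,u(s+k\,e_i)=0,
$$
where the polynomials $p_{i,0},\dots,p_{i,m}\in\C[s_1,\dots,s_d]$ are not all zero.
\end{assumption}

No condition is imposed on the zeros of the $p_{i,k}$. In particular, $u$ need not be determined by finitely many of its values.

\begin{theorem}
\label{thm1}
Let $u$ satisfy Assumption \ref{ass1}. Then there exist an integer $q\ge1$, a finite union $\mathcal S$ of sets
$$
\sigma\cap(c+q\,\Z^d),\qquad c\in\Z^d,\quad \sigma \text{ an open rational polyhedral cone},
$$
and constants $C,\delta>0$ such that
$$
\forall\, N\ge1,\qquad \#\big( (Z(u)\,\triangle\,\mathcal S)\cap\B_N\big)\le C\,N^{d-\delta}.
$$
\end{theorem}

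Every set $\mathcal S$ of this form occurs, since the indicator function of its complement satisfies Assumption \ref{ass1}. For $d\ge2$, the example $u(s)=s_1-s_2^2$ shows that an infinite exceptional set is unavoidable. We make no claim about Rubel's finiteness question for $d=1$. Any field of characteristic zero may replace $\C$, because the data generate a countable field, which embeds in $\C$.

Recall that a power series is \emph{D-finite} if its partial derivatives span a finite dimensional vector space over $\C(x_1,\dots,x_d)$. Rational and algebraic series are D-finite.

\begin{corollary}
\label{coro1}
Let $\sum_{s\in\N^d}u(s)\,x^s$ be D-finite. Then $u$, extended by zero to $\Z^d$, satisfies the conclusion of Theorem \ref{thm1}. In particular, the proportion of vanishing coefficients in $\{0,\dots,N\}^d$ equals $\rho+O(N^{-\delta})$ for some rational number $\rho$ and some $\delta>0$.
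\end{corollary}

We next consider the powers of a Laurent polynomial.

\begin{assumption}
\label{ass2}
The differences of the exponents that occur in $f\in\C[x_1^{\pm1},\dots,x_d^{\pm1}]$ generate the group $\Z^d$, with $d\ge1$.
\end{assumption}

This is only a normalization. Any $f$ with at least two terms satisfies it after we divide by a monomial and replace $\Z^d$ by the lattice generated by these differences. We let $P$ denote the Newton polytope of $f$, that is, the convex hull of its exponents, and we set $V:=d!\,\vol(P)$.

\begin{theorem}
\label{thm2}
Let $f$ satisfy Assumption \ref{ass2}, let $g$ be a nonzero Laurent polynomial, and let $\delta:=1/\max(3,V+1)$. Then there exists $C>0$ such that
\begin{equation}
\label{estim2}
\forall\, n\ge1,\qquad \#\big\{\ell\in nP\cap\Z^d \ \big|\ [x^\ell]\,g f^n=0\big\}\le C\,n^{d-\delta}.
\end{equation}
In particular, $\T(gf^n)=\vol(P)\,n^d+O(n^{d-\delta})$.
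\end{theorem}

There is no genericity assumption on the coefficients of $f$. The coefficients of $gf^n$ are those of the rational function $g/(1-tf)$. Theorem \ref{thm2} adds two things to Theorem \ref{thm1} for this sequence: no residue class vanishes in any subcone of the cone over $P$, and the estimate holds for each $n$ rather than on average. We do not claim that $\delta$ is optimal, but the left hand side of \eqref{estim2} can be of order at least $n^{d-1}$, see Section \ref{section5}. We also show there that $\T(f^n)$ need not be eventually a quasi-polynomial.

The proof gives the size of the coefficients as well. A \emph{saddle point} for the velocity $v\in\C^d$ is a point $x\in(\C^*)^d$ such that $f(x)\ne0$ and $\theta_if(x)=v_i\,f(x)$ for all $i$. For real $v$, its \emph{height} is $\log|f(x)|-\sum_i v_i\log|x_i|$.

\begin{theorem}
\label{thm3}
Let $f$ and $g$ be as in Theorem \ref{thm2}. There exist an open subset $\Omega$ of full measure in $P$ and a continuous function $\Lambda:\Omega\to\R$ with the following properties. For every $v\in\Omega$, $\Lambda(v)$ is the height of a saddle point for $v$. For every $\eta>0$, the inequalities
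$$
{\rm e}^{n(\Lambda(\ell/n)-\eta)}\le\big|[x^\ell]\,gf^n\big|\le{\rm e}^{n(\Lambda(\ell/n)+\eta)}
$$
hold for all but $o(n^d)$ of the points $\ell\in n\Omega\cap\Z^d$, as $n\to\infty$.
\end{theorem}

When $f$ is the generating function of a probability distribution and $g=1$, $-\Lambda$ is Cram\'er's rate function. For complex coefficients, analytic combinatorics in several variables \cite{PWM,BMP} expresses coefficients, under suitable hypotheses, as sums of saddle point contributions. Several saddle points may have the same height on an open set of velocities, and their contributions may then cancel. Theorem \ref{thm3} says that such interference seldom changes the exponential order.

Both proofs gather finitely many shifts of the sequence into a vector $U$ that solves a first order system, and then separate two kinds of zeros. The vanishing of the whole vector $U$ propagates from point to point, and only rational hyperplanes can stop it. At the other zeros, a short configuration of zeros forces a determinant to vanish, and \eqref{zeros} applies once that determinant is known to be a nonzero polynomial.

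\section{Proof of Theorem \ref{thm1}}

\subsection{Propagation of zeros}

The special role of rational hyperplanes is known for hypergeometric terms \cite{AP} and for holonomic difference modules \cite{LS}. Here it will come from a theorem of Pila \cite{Pila}: an absolutely irreducible hypersurface of degree $m$ in dimension $d\ge2$ contains $O_\alpha(N^{d-2+1/m+\alpha})$ points of $\B_N$, for every $\alpha>0$.

\begin{lemma}
\label{lem:propagation}
Let $W\subset\Z^d$ and let $D\in\C[s]$ be a nonzero polynomial. Assume that if $s\in W$ and $D(s)\ne0$, then $s\pm e_i\in W$ for all $i$. Then there is a finite family $\mathcal H$ of rational hyperplanes through the origin, which can be chosen to contain any prescribed finite family, with the following property. For each chamber $\sigma$, there exist $w\in\sigma\cap\Z^d\setminus\{0\}$, $W_\sigma\in\{\emptyset,\Z^d\}$ and $C>0$ such that the set $E:=\sigma\cap(W\triangle W_\sigma)$ satisfies:
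\begin{itemize}
\item[(i)] for all large integers $k$, $D(kw)\ne0$ and $kw\notin E$;
\item[(ii)] for all $N\ge1$, the points of $E\cap\B_N$ at distance more than $C$ from $\partial\sigma$ lie on at most $C\,N^{d-4/3}$ lines parallel to $w$.
\end{itemize}
In particular, $\#(E\cap\B_N)=O(N^{d-1/3})$.
\end{lemma}

\begin{proof}
Expand the coefficients of $D$ in a basis of the $\Q$-vector space that they span. This gives a nonzero rational polynomial that vanishes at all integer zeros of $D$, so we may assume $D\in\Q[s]$. Write $D=D_1D_2$, where $D_1$ is a product of rational polynomials of degree one and $D_2$ has no such factor. We claim that
\begin{equation}
\label{thin}
\#\{s\in\B_N \, | \, D_2(s)=0\}\le C\,N^{d-4/3}.
\end{equation}
For $d=1$ the set is empty. For $d\ge2$, consider an irreducible factor of $D_2$ over $\Q$. If it is absolutely irreducible, we apply Pila's theorem with $m\ge2$ and $\alpha=1/6$. Otherwise its integer zeros are common zeros of two coprime conjugate factors. They lie on a variety of dimension at most $d-2$, which contains $O(N^{d-2})$ points of $\B_N$. This proves \eqref{thin}.

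Let $\mathcal H$ consist of the prescribed hyperplanes, the coordinate hyperplanes, and the kernels of the linear parts of the factors of $D_1$. Fix a chamber $\sigma$, and choose $w\in\sigma\cap\Z^d$ at which the top degree homogeneous part of $D$ does not vanish. If $\Gamma$ is a narrow enough open convex cone around $w$ and $\rho>0$ is large enough, then $D$ has no real zero within distance $1$ of the convex set
$$
\Gamma_\rho:=\{y\in\Gamma \, | \, y\cdot w>\rho\}.
$$
Membership in $W$ is constant along any path that avoids the zeros of $D$. It is therefore constant on $\Gamma_\rho\cap\Z^d$, and we choose $W_\sigma$ so that it agrees with $W$ there. This gives (i).

Fix a path $\gamma$ from $0$ to $w$, and a positive integer $K$ such that $\B_N+KNw\subset\Gamma_\rho$ for all integers $N\ge1$. Let $s\in E\cap\B_N$ be at distance more than $C$ from $\partial\sigma$. The paths $s+kw+\gamma$, $0\le k<KN$, join $s$ to a point of $\Gamma_\rho$. Since $s\in E$, one of them contains a zero $z$ of $D$. Because $\sigma$ is a convex cone, all the points $s+kw$ are at distance more than $C$ from the hyperplanes of $\mathcal H$. For $C$ large enough this forces $D_1(z)\ne0$. Hence $z$ is a zero of $D_2$ with $|z|=O(N)$, and $s\in z-\gamma+\Z w$. Now (ii) follows from \eqref{thin}. The last assertion holds because each line contains $O(N)$ points of $\B_N$.
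\end{proof}

\subsection{Choosing the modulus}

Let $\mathcal E$ be the space of sequences on $\Z^d$ modulo those that are annihilated by a nonzero polynomial. It is a vector space over the field $\C(s)$. The shifts $(\tau^tu)(s):=u(s+t)$ act on $\mathcal E$ by semilinear bijections, so they map subspaces to subspaces of the same dimension.

If $u=0$ in $\mathcal E$, then Theorem \ref{thm1} holds with $\mathcal S=\Z^d$, by \eqref{zeros}. We assume from now on that $u\ne0$ in $\mathcal E$. For $q\ge1$, let $M_q\subset\mathcal E$ be the span of the $\tau^{qt}u$, $t\in\Z^d$. In $\mathcal E$, each recurrence of Assumption \ref{ass1} can be solved for its highest and for its lowest shift with a nonzero coefficient. Hence $M_1$ is spanned by the $\tau^tu$ with $t\in\{0,\dots,m\}^d$, and all the $M_q$ have finite dimension.

We fix $q$ such that $\dim M_q$ is minimal, and we set
$$
M:=M_q,\qquad r:=\dim M\ge1,\qquad u_t:=\tau^{qt}u .
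$$
For $k\ge1$ we have $M_{qk}\subset M$, hence $M_{qk}=M$. Applying a shift, we obtain
\begin{equation}
\label{span}
\forall\, t_0\in\Z^d,\quad\forall\, k\ge1,\qquad \operatorname{span}\{u_t \, | \, t\in t_0+k\Z^d\}=M .
\end{equation}
The next lemma makes this quantitative. Lowering a dimension by intersecting a set with its translates is the idea of Szemer\'edi's cube lemma, and it is used in \cite{BGT}. A \emph{cube of side $L$} is a product of $d$ intervals of $L$ consecutive integers.

\begin{lemma}
\label{lem:flats}
Let $H\subset M$ be a subspace of dimension at most $k$, where $0\le k<r$. Then any cube of side $L$ contains at most $3\,L^{d-2^{-k}}$ points of $\mathcal F(H):=\{t\in\Z^d \, | \, u_t\in H\}$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. For $k=0$, the set $\mathcal F(H)$ is empty. Let $k\ge1$ and assume that $\mathcal F(H)$ is nonempty. Suppose that for every $i$ there were an integer $j_i\ge1$ with $\tau^{qj_ie_i}H=H$. Then $\mathcal F(H)$ would contain a coset of $j_1\cdots j_d\,\Z^d$, contradicting \eqref{span}. So there is an index $i$ such that, for all $j\ne0$, the space
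$$
H_j:=H\cap\tau^{-qje_i}H
$$
has dimension at most $k-1$.

If $t$ and $t+je_i$ both belong to $\mathcal F(H)$, then $t\in\mathcal F(H_j)$. Let $\nu$ be the number of points of $\mathcal F(H)$ in the cube. We count the ordered pairs of such points that lie on a common line parallel to $e_i$. The Cauchy--Schwarz inequality and the induction hypothesis give
$$
\frac{\nu^2}{L^{d-1}}\le\nu+2L\cdot3\,L^{d-2^{1-k}} .
$$
Since $\nu\le L^d$ and $2^{1-k}\le1$, we get $\nu^2\le7\,L^{2d-2^{1-k}}$, which completes the induction.
\end{proof}

\subsection{Counting the zeros}

Choose $a_1=0,a_2,\dots,a_r\in\Z^d$ such that $(u_{a_1},\dots,u_{a_r})$ is a basis of $M$. Let $U(s)$ be the column vector with entries $u(s+qa_j)$. For $e\in\{\pm e_1,\dots,\pm e_d\}$, we express each $u_{a_j+e}$ in this basis and clear denominators. By the definition of $\mathcal E$, we obtain a nonzero polynomial $D$ and polynomial matrices $B_e$ such that
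\begin{equation}
\label{system1}
\forall\, s\in\Z^d,\qquad D(s)\,U(s+qe)=B_e(s)\,U(s).
\end{equation}
Iterating \eqref{system1} along a shortest path from $0$ to $t$ gives
\begin{equation}
\label{iterate}
\forall\, s\in\Z^d,\qquad D_t(s)\,u(s+qt)=\beta_t(s)\,U(s),
\end{equation}
where $D_t$ is a nonzero polynomial and $\beta_t$ is a row of polynomials of degree at most $C|t|$. Thus $\beta_t/D_t$ is the row of coordinates of $u_t$ in our basis. We split $Z(u)$ into
$$
Z_0:=\{s \, | \, U(s)=0\}\qquad\text{and}\qquad Z_1:=\{s \, | \, u(s)=0,\ U(s)\ne0\}.
$$

\paragraph{The set $Z_1$.} Let $\kappa:=2^{1-r}$ and $L:=\lfloor N^{1/(dr+2)}\rfloor$. We tile each residue class $c+q\Z^d$ by blocks $c+qQ$, where $Q$ is a cube of side $L$. At most $C(N/L)^d$ blocks meet $\B_N$. Those that contain at most $3L^{d-\kappa}$ zeros of $u$ contribute at most $CN^dL^{-\kappa}$ points to $Z_1\cap\B_N$.

Let $s\in Z_1$ belong to a block with more than $3L^{d-\kappa}$ zeros. The vectors $t$ such that $s+qt$ is one of these zeros lie in a cube of side $L$, and also in $\B_L$. By Lemma \ref{lem:flats} with $k=r-1$, the corresponding $u_t$ span $M$. We extract a basis $u_{t_1},\dots,u_{t_r}$. Then
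$$
\Delta:=\det(\beta_{t_1},\dots,\beta_{t_r})
$$
is a nonzero polynomial of degree at most $CL$. By \eqref{iterate}, each row $\beta_{t_j}(s)$ annihilates the nonzero vector $U(s)$, so $\Delta(s)=0$. There are at most $(2L+1)^{dr}$ such polynomials. Using \eqref{zeros}, we conclude that
\begin{equation}
\label{Z1}
\#(Z_1\cap\B_N)\le C\,N^dL^{-\kappa}+C\,L^{dr+1}N^{d-1}\le C\,N^{d-\delta},\qquad \delta:=\frac{2^{1-r}}{dr+2}\le\frac13 .
\end{equation}

\paragraph{End of the proof.} Let $c\in\{0,\dots,q-1\}^d$. By \eqref{system1}, Lemma \ref{lem:propagation} applies to the set $W:=\{t \, | \, U(c+qt)=0\}$ and the polynomial $D(c+qt)$. Up to $O(N^{d-1/3})$ points of $\B_N$, the set $W$ therefore consists of the lattice points in a union of chambers. For a chamber $\sigma$, the sets $c+q\,(\sigma\cap\Z^d)$ and $\sigma\cap(c+q\Z^d)$ differ only within a bounded distance of $\partial\sigma$, hence by $O(N^{d-1})$ points of $\B_N$. Taking the union over $c$, we find a set $\mathcal S$ of the required form that differs from $Z_0$ by $O(N^{d-1/3})$ points of $\B_N$. Together with \eqref{Z1}, this proves Theorem \ref{thm1}.

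\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

In this section, $f$ satisfies Assumption \ref{ass2}, $g\ne0$ is fixed, and
$$
u(n,\ell):=[x^\ell]\,gf^n\qquad (n\in\N,\ \ell\in\Z^d).
$$

\subsection{The saddle points}

Let $X:=\{x\in(\C^*)^d \, | \, f(x)\ne0\}$, and define $h:X\to\C^d$ by $h_i:=\theta_if/f$. The saddle points for $v$ form the fibre $h^{-1}(v)$.

We first check that $h$ is dominant. Choose a real linear form $\lambda$ that is injective on $\Z^d$. Dividing $f$ by its lowest term for $\lambda$ only adds a constant to $h$. After this division, there is a formal expansion $\log f=\sum c_m x^m$, with finitely many nonzero terms in each half-space $\{\lambda\le A\}$. The exponents $m$ with $c_m\ne0$ span $\R^d$, because those of $f$ do. The Cauchy--Binet formula gives
$$
\det(\theta_ih_j)=\sum_{\{m_1,\dots,m_d\}}\det(m_1,\dots,m_d)^2\,c_{m_1}\cdots c_{m_d}\,x^{m_1+\dots+m_d}.
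$$
Among the bases of $\R^d$ formed by these exponents, the one selected greedily by increasing $\lambda$ is the unique minimizer of $\lambda(m_1+\dots+m_d)$. Its term cannot cancel, so the Jacobian of $h$ is not identically zero.

Outside an algebraic hypersurface of $\C^d$, the map $h$ is therefore a covering of some degree $r\ge1$. The saddle points are then isolated solutions of $d$ equations whose Newton polytopes are contained in $P$. Bernstein's theorem \cite{Bernstein} bounds the number of such solutions by $d!\,\vol(P)$, so $r\le V$.

The next lemma is where the full strength of Assumption \ref{ass2} is used. It is essential that the velocities are allowed to be complex.

\begin{lemma}
\label{lem:moduli}
After a change of basis of $\Z^d$, there is a nonempty open set $\mathcal O\subset\C^d$ such that each $v\in\mathcal O$ has $r$ saddle points, and their first coordinates have pairwise distinct moduli.
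\end{lemma}

\begin{proof}
Let $x^{(1)},\dots,x^{(r)}$ be the holomorphic branches of $h^{-1}$ on a small ball. Suppose that $x^{(i)}=c\,x^{(j)}$, coordinatewise, for a constant $c\in(\C^*)^d$. Then $h(cx)=h(x)$ on an open set, so the rational function $f(cx)/f(x)$ is constant. Hence $c^\ell$ takes the same value at all exponents $\ell$ of $f$. Assumption \ref{ass2} gives $c=(1,\dots,1)$, that is, $i=j$.

For $i\ne j$, the holomorphic map $\log x^{(i)}-\log x^{(j)}$ is thus nonconstant. The vectors $m$ for which $m\cdot(\log x^{(i)}-\log x^{(j)})$ is constant form a proper subspace of $\C^d$. We choose a primitive vector $m\in\Z^d$ outside these finitely many subspaces, and we take $x^m$ as the new first coordinate. The real part of a nonconstant holomorphic function on a ball vanishes on a closed set with empty interior. The lemma follows.
\end{proof}

This change of basis does not affect the statements to be proved, and we make it once and for all. Let
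$$
\F:=\C(v_1,\dots,v_d),\qquad R:=\F[x_1^{\pm1},\dots,x_d^{\pm1},f^{-1}],\qquad I:=(h_1-v_1,\dots,h_d-v_d).
$$
The substitution $v=h(x)$ identifies $R/I$ with the field $\C(x)$, which has degree $r$ over $\F$. By Lemma \ref{lem:moduli}, $x_1$ separates the points of a general fibre of $h$, so it generates this extension. Since $g\ne0$, the elements
$$
b_j:=g\,x_1^{-j},\qquad 0\le j<r,
$$
form a basis of $R/I$ over $\F$. Accordingly, we introduce the column vector
$$
U(n,\ell):=\big([x^\ell]\,b_jf^n\big)_{0\le j<r}=\big(u(n,\ell+je_1)\big)_{0\le j<r}.
$$

\subsection{A slowly varying system}

Let $\eps$ be a new indeterminate and let $\nabla_i:=\eps\,\theta_i+h_i-v_i$. These operators commute, because $\theta_ih_j=\theta_jh_i$. If $\psi\in\C[x^{\pm1},f^{-1}]$ and $n$ is large enough, then $\psi f^n$ is a Laurent polynomial, and $[x^\ell]\,\theta_i(\psi f^n)=\ell_i\,[x^\ell]\,\psi f^n$. In other words,
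\begin{equation}
\label{ibp}
[x^\ell]\,(\nabla_i\psi)f^n=0\qquad\text{when }\ \eps=1/n,\quad v=\ell/n .
\end{equation}

We use the following result of Matsubara-Heo and Telen \cite[Theorem 1.2]{MHT}, whose parameters are $s=-1/\eps$ and $\nu=-v/\eps$ in our notation. If $R':=R\otimes_\F\F(\eps)$, then
\begin{equation}
\label{dimension}
\dim_{\F(\eps)}R'\Big/\sum_i\nabla_iR'=\dim_{\F(\eps)}R'/IR' ,
\end{equation}
both sides being the absolute value of the Euler characteristic of $X$. The right hand side equals $r$. The next lemma is a form of the degeneration $\eps\to0$ studied in \cite{MHT}. We derive it from \eqref{dimension} because we need it at integer parameters.

\begin{lemma}
\label{lem:reduction}
Let $\psi\in\C[x^{\pm1},f^{-1}]$. There exist polynomials $c,c_0,\dots,c_{r-1}\in\C[\eps,v]$, with $c(0,\cdot)\ne0$, such that for all large $n$ and all $\ell\in\Z^d$,
$$
c(1/n,\ell/n)\,[x^\ell]\,\psi f^n=\sum_{j=0}^{r-1}c_j(1/n,\ell/n)\,u(n,\ell+je_1).
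$$
Moreover, $c(0,h)\,\psi=\sum_jc_j(0,h)\,b_j$ on $X$.
\end{lemma}

\begin{proof}
By \eqref{dimension}, there is a relation
\begin{equation}
\label{relation}
c\,\psi-\sum_jc_j\,b_j=\sum_i\nabla_i\psi_i ,
\end{equation}
with $\psi_i\in R[\eps]$ and with $c,c_j\in\F[\eps]$ not all zero. Suppose that $c$ and all the $c_j$ vanish at $\eps=0$. Then $\sum_i(h_i-v_i)\,\psi_i|_{\eps=0}=0$. The ring $R$ is regular and $I$ is a maximal ideal of height $d$, so the Koszul complex of its $d$ generators is exact in positive degrees. Hence
$$
\psi_i|_{\eps=0}=\sum_k(h_k-v_k)\,\psi_{ik},\qquad\psi_{ik}=-\psi_{ki}\in R .
$$
Since the $\nabla_i$ commute, replacing $\psi_i$ by $\psi_i-\sum_k\nabla_k\psi_{ik}$ does not change the right hand side of \eqref{relation}. The new $\psi_i$ are divisible by $\eps$, so we can divide \eqref{relation} by $\eps$.

After finitely many such steps, the polynomials $c,c_j$ do not all vanish at $\eps=0$. Setting $\eps=0$ in \eqref{relation} gives $c(0,v)\,\psi=\sum_jc_j(0,v)\,b_j$ in $R/I$. The $b_j$ are independent, so $c(0,\cdot)\ne0$. We multiply \eqref{relation} by a nonzero polynomial in $v$ to clear all denominators in $v$, and we conclude with \eqref{ibp}.
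\end{proof}

For $w=(w_0,w')\in\Z\times\Z^d$, set $\phi_w:=f^{w_0}x^{-w'}$. Let $e$ run over the $2d+2$ signed basis vectors of $\Z^{1+d}$. We apply Lemma \ref{lem:reduction} to $\psi=1$ and to all the $\psi=\phi_e\,b_j$, and we let $D(\eps,v)$ be the product of the resulting polynomials $c$. Then $D(0,\cdot)\ne0$. There are an integer $n_0\ge1$, polynomial matrices $B_e$ and a polynomial row $\omega$ such that, for $s=(n,\ell)$ with $n\ge n_0$,
\begin{align}
D(1/n,\ell/n)\,U(s+e)&=B_e(1/n,\ell/n)\,U(s),\label{system2}\\
D(1/n,\ell/n)\,[x^\ell]f^n&=\omega(1/n,\ell/n)\,U(s).\label{recover}
\end{align}
After multiplying $D$, $B_e$ and $\omega$ by a polynomial in $v$, we may also assume that if $D(0,v)\ne0$, then $h$ is a covering of degree $r$ near $v$ and $x_1$ is injective on $h^{-1}(v)$.

Set $A_e:=B_e/D$. We divide the last identity of Lemma \ref{lem:reduction} by $g$, and obtain, for $D(0,v)\ne0$ and $x\in h^{-1}(v)$,
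\begin{equation}
\label{eigen}
A_e(0,v)\,\mathbf y(x)=\phi_e(x)\,\mathbf y(x),\qquad \mathbf y(x):=(1,x_1^{-1},\dots,x_1^{1-r})^{\top}.
\end{equation}
The $r$ vectors $\mathbf y(x)$ form a basis of $\C^r$. In particular, $A_e(0,v)$ is invertible.

\subsection{The zeros of the vector $U$}

We use the theorem of Duistermaat and van der Kallen \cite{DvdK}: if the Newton polytope of a complex Laurent polynomial contains the origin, then one of its positive powers has a nonzero constant term.

\begin{lemma}
\label{lem:rays}
Let $w=(w_0,w')\in\Z\times\Z^d$ with $w_0\ge1$ and $v:=w'/w_0\in P$. Assume that $D(1/(kw_0),v)\ne0$ for all large integers $k$. Then $U(kw)\ne0$ for infinitely many $k\ge1$.
\end{lemma}

\begin{proof}
Otherwise, by \eqref{recover}, the constant term of $\phi_w^k$ vanishes for all $k\ge k_0$, for some $k_0\ge1$. The Newton polytope of $\phi_w^{k_0}$ is $k_0(w_0P-w')$ and contains the origin. This contradicts the theorem just quoted.
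\end{proof}

\begin{lemma}
\label{lem:U}
The number of points $\ell\in nP\cap\Z^d$ with $U(n,\ell)=0$ is $O(n^{d-1/3})$.
\end{lemma}

\begin{proof}
Set $U(n,\ell):=0$ for $n<0$. By \eqref{system2}, Lemma \ref{lem:propagation} applies in dimension $d+1$ to the set $W:=\{U=0\}$ and the nonzero polynomial
$$
n^{\deg D}\,D(1/n,\ell/n)\,\prod_{j=-1}^{n_0}(n-j).
$$
We include in $\mathcal H$ the hyperplanes spanned by the facets of the cone over $\{1\}\times P$. Let $\sigma$ be a chamber in this cone, with its vector $w$. Then $w_0\ge1$ and $w'/w_0\in P$. Property (i) and Lemma \ref{lem:rays} show that $W_\sigma=\emptyset$.

By (ii), a point $(n,\ell)\in W$ with $\ell\in nP$ therefore lies either within a bounded distance of a hyperplane of $\mathcal H$, or on one of $O(n^{d-1/3})$ lines parallel to these vectors $w$. For a given large $n$, there are $O(n^{d-1})$ points of the first kind. Each of the lines contains at most one point of the second kind, since $w_0\ne0$.
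\end{proof}

\subsection{Proof of Theorem \ref{thm2}}

We write $A$ and $B$ for the matrices $A_e$ and $B_e$ with $e=(0,e_1)$, and $\pi$ for the row $(1,0,\dots,0)$. We fix $v_*\in\mathcal O$ with $D(0,v_*)\ne0$, and we set $A_*:=A(0,v_*)$. By \eqref{eigen} and Lemma \ref{lem:moduli}, $A_*$ has eigenvalues $\lambda_j$ and eigenvectors $\mathbf y_j$ such that
$$
0<|\lambda_1|<\dots<|\lambda_r|,\qquad \pi\,\mathbf y_j=1 .
$$
The monotonicity argument in the next proof goes back to Poincar\'e's theorem on difference equations.

\begin{lemma}
\label{lem:gaps}
There exist $\eta_0>0$ and an integer $G\ge1$ with the following property. Let $L\ge1$, let the matrices $A_t$ satisfy $\|A_t-A_*\|\le\eta_0$ for $0\le t<L$, and let $Y_{t+1}=A_tY_t$ with $Y_0\ne0$. Then $\pi Y_t$ cannot vanish at $r$ times $t_1<\dots<t_r$ in $[0,L]$ whose consecutive differences are all at least $G$.
\end{lemma}

\begin{proof}
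For $\eta_0$ small, the $A_t$ are invertible. We set $A_t:=A_*$ for the other $t\in\Z$ and extend $Y_t$ to all $t\in\Z$. Write $Y_t=\sum_jz_j(t)\,\mathbf y_j$, and let $J(t)$ be the smallest index at which $|z_j(t)|$ is maximal. We have
$$
|z_j(t+1)-\lambda_j\,z_j(t)|\le C\,\eta_0\,|z_{J(t)}(t)| .
$$
For $\eta_0$ small and $j<J(t)$, this implies $|z_j(t+1)|<|z_{J(t)}(t+1)|$. Hence $J$ is nondecreasing, and it has at most $r-1$ jumps.

We claim that there is a large integer $k$ such that, if $\eta_0\le1/k$ and $J$ is constant on $[t-k,t+k]$, then $\pi Y_t\ne0$. Otherwise, take a counterexample for each large $k$, translated so that $t=0$ and normalized so that $\max_j|z_j(0)|=1$. Along a subsequence, $J(0)$ equals a fixed index $i$ and $z(0)$ converges to a vector $z^*$. For each $t\in\Z$, $z_j(t)$ then converges to $\lambda_j^tz_j^*$. We obtain
$$
|z_i^*|=1,\qquad \sum_jz_j^*=0,\qquad |\lambda_j|^t|z_j^*|\le|\lambda_i|^t\quad\text{for all } j \text{ and all } t\in\Z .
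$$
The moduli $|\lambda_j|$ are distinct, so the last inequality forces $z_j^*=0$ for $j\ne i$. This contradicts the first two relations and proves the claim.

We take $\eta_0:=1/k$ and $G:=2k+1$. If $\pi Y_{t_j}=0$ for $j=1,\dots,r$, then $J$ jumps in each of the $r$ disjoint intervals $[t_j-k,t_j+k]$, which is impossible.
\end{proof}

Call $(t_1,\dots,t_r)\in\Z^r$ an \emph{$L$-pattern} if $t_1=0$, $t_r\le L$, and $t_{j+1}-t_j\ge G$ for all $j$. There are at most $L^{r-1}$ such patterns. We cut each lattice line parallel to $e_1$ into \emph{blocks} of $L$ consecutive points. If $Z$ is a subset of a block, then for every $\ell\in Z$, except at most the last $rG$, there is an $L$-pattern such that all the points $\ell+t_je_1$ belong to $Z$. It is obtained by taking every $G$-th point of $Z$, starting from $\ell$.

Let now $n$ be large and $L:=\lfloor n^{1/(r+1)}\rfloor$. For $0\le t\le L$, define a row of polynomials in $v$ by
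$$
\beta_t(v):=\pi\,B\Big(\frac1n,v+\frac{t-1}{n}\,e_1\Big)\cdots B\Big(\frac1n,v+\frac1n\,e_1\Big)\,B\Big(\frac1n,v\Big),\qquad\beta_0:=\pi .
$$
For each $L$-pattern, $\Delta:=\det(\beta_{t_1},\dots,\beta_{t_r})$ is a polynomial of degree at most $CL$. Since $L/n\to0$, the matrices $A(1/n,v_*+te_1/n)$, $0\le t<L$, are well defined and within $\eta_0$ of $A_*$. They are nonzero multiples of the corresponding values of $B$. Lemma \ref{lem:gaps} therefore gives $\Delta(v_*)\ne0$, so $\Delta$ is not the zero polynomial.

Let $Z_1$ be the set of $\ell\in nP\cap\Z^d$ such that $u(n,\ell)=0$ and $U(n,\ell)\ne0$. By \eqref{system2}, the relation $u(n,\ell+te_1)=0$ implies $\beta_t(\ell/n)\,U(n,\ell)=0$. Consequently, all but at most $rG$ points of $Z_1$ in each block satisfy $\Delta(\ell/n)=0$ for some $L$-pattern. The polytope $nP$ meets $O(n^d/L)$ blocks, and \eqref{zeros} gives
$$
\#Z_1\le C\,\frac{n^d}{L}+C\,L^{r}\,n^{d-1}\le C\,n^{d-1/(r+1)} .
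$$
Since $r\le V$, this bound and Lemma \ref{lem:U} prove \eqref{estim2} for large $n$, and hence for all $n\ge1$ after increasing $C$. The support of $gf^n$ lies within a bounded distance of $nP$, and $\#(nP\cap\Z^d)=\vol(P)\,n^d+O(n^{d-1})$. The formula for $\T(gf^n)$ follows, and Theorem \ref{thm2} is proved.

\subsection{Proof of Theorem \ref{thm3}}

Let $\Omega$ be the set of interior points $v$ of $P$ with $D(0,v)\ne0$. It is open and has full measure in $P$. Finite unions of closed cubes in $\Omega$ exhaust $P$ up to an arbitrarily small volume. It is therefore enough to work over one closed cube $\K\subset\Omega$ with nonempty interior.

\paragraph{The size of $U$.} For $n$ large and $\ell/n$ in a neighbourhood of $\K$, the matrices $A_e(1/n,\ell/n)$ are well defined and uniformly bounded. Let $\Sigma$ be the set of lattice points $(n,\ell)$ with $n\ge n_1$ and $\ell\in n\K$, where $n_1$ is large. Applying \eqref{system2} along a path close to a segment, we get
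\begin{equation}
\label{lipschitz}
\forall\, s,s'\in\Sigma,\qquad\|U(s')\|\le{\rm e}^{C|s-s'|}\,\|U(s)\| .
\end{equation}
By Lemma \ref{lem:rays}, $U$ is nonzero at some point of $\Sigma$, hence at all of them.

We use Perron's theorem in the form given in \cite{Pituk}: if $Y_{k+1}=M_kY_k$, if $M_k\to M$, and if no $Y_k$ is zero, then $\|Y_k\|^{1/k}$ converges to the modulus of an eigenvalue of $M$. Let $v=w'/w_0$ be a rational point of $\K$, with $w=(w_0,w')$ integral and $w_0\ge1$. Following a fixed path from $0$ to $w$, we obtain $U((k+1)w)=M_k\,U(kw)$ for large $k$, where $M_k$ converges to a product of matrices $A_e(0,v)$. By \eqref{eigen}, the eigenvalues of this product are the numbers $\phi_w(x)$, $x\in h^{-1}(v)$. Hence
$$
\Lambda(v):=\lim_{k\to\infty}\frac{\log\|U(kw)\|}{k\,w_0}
$$
exists and is the height of a saddle point for $v$. It depends neither on the choice of $w$ nor on $\K$.

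By \eqref{lipschitz}, $\Lambda$ is Lipschitz on the rational points of $\K$, and we extend it by continuity. All its values are heights of saddle points, because $h$ is a finite covering over $\K$. For $(n,\ell)\in\Sigma$ and $n$ large, comparing $(n,\ell)$ with $\lfloor n/w_0\rfloor\,w$ in \eqref{lipschitz} gives
$$
\Big|\frac1n\log\|U(n,\ell)\|-\Lambda(v)\Big|\le C\,\Big|\frac{\ell}{n}-v\Big|+o(1),
$$
where the term $o(1)$ depends on $v$ but not on $\ell$. We let $v$ run over an arbitrarily fine finite net of rational points, and obtain
\begin{equation}
\label{sizeU}
\lim_{n\to\infty}\ \max_{\ell\in n\K\cap\Z^d}\Big|\frac1n\log\|U(n,\ell)\|-\Lambda(\ell/n)\Big|=0 .
\end{equation}
This proves the upper bound in Theorem \ref{thm3}.

\paragraph{The size of $u$.} Say that $\ell$ is \emph{small} if $|u(n,\ell)|<{\rm e}^{-\eta n/2}\,\|U(n,\ell)\|$. In view of \eqref{sizeU}, it remains to show that $n\K$ contains $o(n^d)$ small points.

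This time we fix $L$ independently of $n$. For each $L$-pattern, the determinant of the rows $\pi\,A(0,v)^{t_j}$ is a rational function of $v$, which is nonzero at $v_*$ by Lemma \ref{lem:gaps}. Let $\K_1\subset\K$ be a finite union of closed cubes on which none of these finitely many functions vanishes, with $\vol(\K\setminus\K_1)\le1/L$. For $\ell\in n\K_1$, the vector $(u(n,\ell+t_je_1))_j$ is the image of $U(n,\ell)$ under a matrix whose rows are $\pi\,A(0,\ell/n)^{t_j}+O_L(1/n)$. For large $n$, we deduce that
$$
\max_j|u(n,\ell+t_je_1)|\ge c_L\,\|U(n,\ell)\|\ge c_L'\,\max_j\|U(n,\ell+t_je_1)\| ,
$$
with $c_L,c_L'>0$ independent of $n$ and $\ell$. So for large $n$, the points $\ell+t_je_1$ cannot all be small, and each block contains at most $rG$ small points of $n\K_1$. The number of small points in $n\K$ is thus at most $Cn^d/L$ for large $n$, with $C$ independent of $L$. Letting $L\to\infty$ completes the proof of Theorem \ref{thm3}.

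\section{Consequences and examples}
\label{section5}

\subsection{D-finite power series}

We prove Corollary \ref{coro1}. It is known that the coefficients of a D-finite series $F$ satisfy Assumption \ref{ass1}, and we recall the dimension count, which is due to Lipshitz \cite{Lipshitz}. Let $F_1,\dots,F_m$ be derivatives of $F$, with $F_1=F$, that span all derivatives over $\C(x)$. There is a nonzero polynomial $p$ such that each $p\,\theta_iF_j$ is a combination of $F_1,\dots,F_m$ with polynomial coefficients. Fix $i$. By induction, the series
$$
p^k\,x_i^j\,\theta_1^{\alpha_1}\cdots\theta_d^{\alpha_d}F,\qquad j+\alpha_1+\dots+\alpha_d\le k,
$$
are such combinations, with coefficients of degree $O(k)$. There are $\binom{k+d+1}{d+1}$ of them, and they lie in a complex vector space of dimension $O(k^d)$. For large $k$ we get a relation $\sum_jx_i^j\,p_j(\theta)F=0$, with polynomials $p_j$ that are not all zero. Its coefficient of $x^s$ reads
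$$
\forall\, s\in\Z^d,\qquad\sum_jp_j(s-je_i)\,u(s-je_i)=0 .
$$
Hence Theorem \ref{thm1} applies. The set $\mathcal S$ constructed in its proof is a disjoint union of sets $\sigma\cap(c+q\Z^d)$. Each of them contains $q^{-d}\vol(\sigma\cap[0,1]^d)\,N^d+O(N^{d-1})$ points of $\{0,\dots,N\}^d$, and these volumes are rational. Corollary \ref{coro1} follows.

\subsection{Failure of the exact form of Khovanskii's theorem}

\begin{proposition}
Let $f:=1+x+y\,(1-x)^2\,(1+z^2+z^3+z^5+z^6)$. For $n\ge1$, we have $\T(f^n)\equiv1 \pmod 6$ if $n+1$ is a perfect square, and $\T(f^n)\equiv5\pmod 6$ otherwise. In particular, $\T(f^n)$ does not agree with a quasi-polynomial for large $n$.
\end{proposition}

\begin{proof}
Let $p:=1+z^2+z^3+z^5+z^6$. Expanding in powers of $y$ gives
$$
\T(f^n)=\sum_{j=0}^n\T(p^j)\ \T\big((1+x)^{n-j}(1-x)^{2j}\big).
$$
For $j\ge2$, the support of $p^j$ is $\{0\}\cup\{2,3,\dots,6j\}$. This is checked directly for $j=2$ and follows by induction for larger $j$. So $\T(p^j)=6j$, and only $j=0$ and $j=1$ contribute modulo $6$. With $m:=n+1$, we compute
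$$
[x^k]\,(1+x)^{m-2}(1-x)^2=\binom mk\,\frac{(m-2k)^2-m}{m\,(m-1)},\qquad0\le k\le m .
$$
Exactly $2\chi$ of these coefficients vanish, where $\chi=1$ if $m$ is a square and $\chi=0$ otherwise. Therefore
$$
\T(f^n)\equiv(n+1)+5\,(n+2-2\chi)\equiv5+2\chi\pmod 6 .
$$
An integer valued quasi-polynomial is periodic modulo $6$, whereas $\chi$ is not eventually periodic.
\end{proof}

\subsection{Three classical families}

\paragraph{Krawtchouk polynomials.} For $f=1+x+y\,(1-x)$, the coefficient of $x^ky^j$ in $f^n$ is $\binom nj$ times the value at $j$ of the binary Krawtchouk polynomial of degree $k$. If $n$ is even and $j=n/2$, it vanishes for every odd $k$. Thus \eqref{estim2} cannot hold in general with $\delta>1$.

\paragraph{Wigner $3j$ symbols.} By Regge's formula \cite{Regge}, the $3j$ symbols with $j_1+j_2+j_3=n$ are, up to nonzero factors, the coefficients of the $n$-th power of the $3\times3$ determinant. They are indexed by the $3\times3$ matrices of nonnegative integers whose row and column sums all equal $n$, and there are $n^4/8+O(n^3)$ such matrices. After the normalization of Assumption \ref{ass2}, we have $d=4$ and $V=3$. Theorem \ref{thm2} shows that at most $O(n^{15/4})$ of these symbols vanish.

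\paragraph{Powers of the Vandermonde determinant.} The Newton polytope of $\prod_{1\le i<j\le m}(x_i-x_j)$, $m\ge2$, is the permutohedron. The differences of the exponents generate the lattice of integer vectors with sum zero, and the volume of the permutohedron relative to this lattice is $m^{m-2}$. Monical, Tokcan and Yong \cite{MTY} conjectured that, for a fixed exponent $n$ and large $m$, some lattice point of the Newton polytope is missing from the $n$-th power; this is the subject of the recent work \cite{LW}. Theorem \ref{thm2} describes the opposite regime. For fixed $m$ and $n\to\infty$, the $n$-th power has $(1+o(1))\,m^{m-2}\,n^{m-1}$ terms, so almost every lattice point occurs.

\end{document}
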